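# Deterministic Counting in Almost Linear Time for Lattice Spin Systems

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic algorithm for the partition function of an $n$-site spin system with strong spatial mixing on $\mathbb Z^D$, or on any graph whose balls of radius $r$ have $O(r^D)$ vertices. It reaches relative error $\varepsilon$ in time $n\exp\{O(L^{1-1/D}\log^2L)\}$, where $L$ is of order $\log(n/\varepsilon)$. This is $n^{1+o(1)}\varepsilon^{-o(1)}$ throughout the mixing regime. Earlier algorithms of this generality, randomised or not, lose a power of $n$ and a power of $1/\varepsilon$. The method has two elements: (i) an approximate solution of a multiplicative Poisson equation, built from a tractable surrogate of the target, which leaves only small local residuals, and (ii) a deterministic evaluation of the expected product of these residuals. Applications include the Ising model at every temperature above the critical one and the computation of $k$ digits of the hard-square entropy in time $\exp\{O(\sqrt k\log^2k)\}$. Under the randomised exponential time hypothesis, the exponent $1-1/D$ is optimal.

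## 1 Introduction

Partition functions have been a central object of Monte Carlo computation at least since Jerrum, Valiant and Vazirani (1986) reduced approximate counting to sampling. For many spin systems with $n$ sites, one sample now costs nearly linear time. Counting has not kept pace. The standard reductions use about $n/\varepsilon^2$ samples to reach relative error $\varepsilon$ (Štefankovič, Vempala and Vigoda, 2009), for a total cost of about $n^2/\varepsilon^2$. Deterministic methods have no sampling error, but the exponent in their running time grows as correlations become stronger. Even on the square lattice, it has been open whether counting can be done in almost linear time wherever strong spatial mixing holds.

We show that it can, in every dimension and without randomness. The strength of the correlations affects only a lower-order factor in the running time, and the dependence on $1/\varepsilon$ is smaller than any power. We also prove a conditional lower bound which determines this dependence up to logarithmic factors in the exponent.

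Let $V$ be a set of $n$ vertices of a graph $\Gamma$, and let $E$ be the set of edges between them. A spin system with spins in $[q]=\{1,\dots,q\}$ is given by nonnegative vertex and edge weights through

$$
w(x)=\prod_{v\in V}\phi_v(x_v)\prod_{uv\in E}\phi_{uv}(x_u,x_v),\qquad Z=\sum_{x\in[q]^V}w(x),\qquad \mu(x)=\frac{w(x)}{Z}.
$$

The task is to compute $\log Z$ with additive error $\varepsilon$. Strong spatial mixing, stated precisely in Section 2.1, says that the influence of a boundary condition on a site decays exponentially with distance, whatever other spins have been fixed.

The quadratic barrier under this condition was first crossed by Anand, Feng, Freifeld, Guo and Wang (2025). They obtained randomised time $\widetilde O(n^{2-c}/\varepsilon^2)$, for a model-dependent $c>0$, on planar graphs of quadratic growth. On graphs of growth exponent $D$, such as $\mathbb Z^D$, their bound is $\widetilde O(n^2\varepsilon^{-2}2^{-c(\log n)^{1/D}})$. Chen, Chen, Liu and Zhang (2026) obtained time $\widetilde O((n/\varepsilon)^{2-c})$ from perfect marginal samplers whose running times have geometric tails. Perfect marginal samplers under strong spatial mixing go back to Anand and Jerrum (2022). Here too the saving $c$ depends on the model.

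Deterministic schemes come from correlation decay (Weitz, 2006), Taylor approximation in a zero-free region (Barvinok, 2016; Patel and Regts, 2017), derandomised local samplers (Feng, Guo, Wang, Wang and Yin, 2023) and coupling independence (Chen, Feng, Guo, Zhang and Zou, 2024). Yin and Zhang (2026) recently removed degree restrictions for several models. All of these take time $(n/\varepsilon)^{C}$ with a model-dependent $C$. For the free energy of the infinite lattice, the algorithms of Gamarnik and Katz (2009), Pavlov (2012) and Marcus and Pavlov (2015) have bounds that are at best polynomial in $1/\varepsilon$.

A related approach is the variance reduction method of Alexopoulos, Dellaportas and Titsias (2022). An exact solution of the Poisson equation of a Markov chain gives an estimator with zero variance. They approximate the solution for a tractable surrogate of the target, which in their case is Gaussian. They then use the same surrogate to control an intractable expectation under the proposal. Like them, we use a tractable surrogate, here for a chain that reveals one spin at a time. The relevant equation is multiplicative, and the surrogate is a Gibbs measure on a ball of constant radius. The residuals are then so small and so local that the remaining expectation can be computed without simulation. The algorithm has three components:

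(a) an approximate solution $G$ of the multiplicative Poisson equation, giving an exact identity $Z=G(\varnothing)\,\mathrm E\prod_v(1+e_v)$;

(b) a representation of the residuals $e_v$ as small local functions of independent variables, so that only $k=O(\log(n/\varepsilon))$ Taylor coefficients of the expectation matter;

(c) an exact computation of these coefficients in time subexponential in $k$.

Each component has antecedents. The multiplicative Poisson equation was studied by Kontoyiannis and Meyn (2003), and the identity in (a) is the twisting identity of sequential Monte Carlo; see Guarniero, Johansen and Lee (2017). That mixing conditions on $\mathbb Z^D$ lead to analyticity and convergent expansions is due to Dobrushin and Shlosman (1987) and Olivieri and Picco (1990). In (b) we use the induction of Dobrushin (1996) and Barvinok's truncation. Component (c) builds on the shifting technique of Baker (1994). Its closest predecessors are the subexponential algorithms of Zbarsky (2019) for counting lattice self-avoiding walks, Nederlof (2020) for counting patterns in planar graphs, and Marx and Pilipczuk (2017) for detecting patterns in graphs of polynomial growth.

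Section 2 develops the three components and ends with the main result, Theorem 1. Section 3 gives applications and the lower bound, Theorem 2. All proofs are in the Appendix.

### 1.1 Some notation

Distances are measured in $\Gamma$, which may be infinite, and $\Delta$ is its maximum degree. We write $B_r(v)$ for the set of vertices of $V$ within distance $r$ of $v$. The set $V$ carries a fixed order $<$.

A *pinning* $\tau$ assigns spins to a subset of $V$, and $\tau+(u,a)$ is its extension by the spin $a$ at an unpinned vertex $u$. Two pinnings *coincide inside* a set if they pin the same vertices there to the same spins. A pinning is *admissible* if every weight that involves only pinned vertices is positive. We write $Z(\tau)$ for the total weight of the configurations extending $\tau$, and $\mu_v^\tau$ for the conditional law of the spin at $v$.

Running times refer to a random access machine that can list the neighbours of a vertex, and test membership of $V$, in constant time. We account for the bit length of all rational numbers. Implied constants depend only on $q$ and the constants $D,C_0,C_1,\gamma$ below, which are known to the algorithm.

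## 2 Partition functions with control variates from the Poisson equation

### 2.1 The general form of the estimator

We work under three assumptions.

**Assumption 1.** There are constants $C_0$ and $D\ge2$ such that every ball of radius $r\ge1$ in $\Gamma$ has at most $C_0r^D$ vertices.

**Assumption 2.** Every weight is either zero or a rational number in $[1/C_0,C_0]$ with at most $b$ bits. Every admissible pinning, including the empty one, extends to a configuration of positive weight.

**Assumption 3 (strong spatial mixing).** There are constants $C_1,\gamma>0$ with the following property. If $\tau,\tau'$ are admissible pinnings of the same set, $v$ is unpinned, and $\tau,\tau'$ coincide inside $B_r(v)$ for an integer $r\ge1$, then
$$
|\mu_v^\tau(a)-\mu_v^{\tau'}(a)|\le C_1e^{-\gamma r}\qquad\text{for all }a\in[q].
$$

The extension property in Assumption 2 holds for all models with positive weights and for the hard-core model. It is implied by the usual permissiveness condition. The weights may vary from site to site.

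For an unpinned vertex $u$, put $P_uG(\tau)=\sum_aG(\tau+(u,a))$. The function $\tau\mapsto Z(\tau)$ solves

$$
P_uG=G,\qquad G=w\ \text{ on complete configurations}. \tag{1}
$$

This is the multiplicative Poisson equation for the process that reveals spins one at a time. Solving it is as hard as computing $Z=Z(\varnothing)$, so we use an approximation.

Let $G$ be any function that is positive on admissible pinnings, zero on the others, and equal to $w$ on complete configurations. Given an enumeration $v_1,\dots,v_n$ of $V$, define a proposal chain by $X_0=\varnothing$ and

$$
\Pr\{X_t=\tau+(v_t,a)\mid X_{t-1}=\tau\}=\frac{G(\tau+(v_t,a))}{P_{v_t}G(\tau)}. \tag{2}
$$

The denominator is positive by Assumption 2. The relative residual of (1) along the chain is

$$
e_{v_t}=\frac{P_{v_t}G(X_{t-1})-G(X_{t-1})}{G(X_{t-1})}. \tag{3}
$$

**Proposition 1.** *For every such $G$ and every enumeration,*
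$$
Z=G(\varnothing)\;\mathrm E\prod_{v\in V}(1+e_v). \tag{4}
$$

If $G$ solves (1), then all residuals vanish and the estimator in (4) has zero variance. To use (4) we must choose $G$ and then deal with the expectation.

### 2.2 Approximation of the Poisson equation by local targets

Fix an integer $\ell\ge1$. For an admissible $\tau$ and an unpinned $v$, restrict $\tau$ to $B_\ell(v)$. Then pin the vertices at distance $\ell+1$ from $v$ in increasing order, each to the smallest spin that preserves admissibility. Call the result $\tau^\circ$, and define the surrogate marginal

$$
p_v^\tau=\mu_v^{\tau^\circ}. \tag{5}
$$

It depends on $\tau$ only inside $B_\ell(v)$. By the Markov property it can be computed by summing over that ball.

We also need a reference configuration that depends locally on $\tau$. Fix a proper colouring of $(V,E)$ with $\Delta+1$ colours. Go through the colour classes in turn, and give each unpinned vertex the smallest spin that preserves admissibility. This produces a configuration $x=x(\tau)$ of positive weight. The spin $x_v$ depends on $\tau$ only inside $B_{\Delta+1}(v)$.

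Let $\tau[v]$ consist of $\tau$ together with the spins $x_u$ for $u<v$. The chain rule gives the first formula below, and the second is our definition of $G$ on admissible pinnings:

$$
Z(\tau)=\frac{w(x)}{\prod_{v\text{ unpinned}}\mu_v^{\tau[v]}(x_v)},\qquad
G(\tau)=\frac{w(x)}{\prod_{v\text{ unpinned}}p_v^{\tau[v]}(x_v)}. \tag{6}
$$

The value $G(\tau)$ may differ from $Z(\tau)$ by a factor exponential in $n$. Its one-step ratios, however, are accurate.

**Proposition 2.** *Let $\rho=2(\ell+\Delta+1)$ and suppose that $\tau'=\tau+(u,a)$ is admissible. Then $G(\tau')/G(\tau)$ depends on $\tau$ only inside $B_\rho(u)$. Moreover,*
$$
\left|\log\frac{G(\tau')}{G(\tau)}-\log\mu_u^\tau(a)\right|\le C_2\ell^De^{-\gamma\ell}, \tag{7}
$$
*where $C_2$ does not depend on $\ell$.*

### 2.3 The expectation under the proposal

For an arbitrary enumeration, (2) can carry dependence across the whole graph. We choose one in which the range of dependence is polynomial in $\ell$. The residuals are exponentially small in $\ell$, so a constant $\ell$ will suffice.

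**Proposition 3.** *There are constants $\ell,K,J,d$, an enumeration of $V$, and independent variables $(U_v)_{v\in V}$ with at most $J$ values each, such that:*

*(i) $e_v$ is a function of $(U_u:u\in B_K(v))$;*

*(ii) the graph $H$ that joins distinct vertices of $V$ at distance at most $2K$ has degrees at most $d$, and $|B_{2Kr}(v)|\le dr^D$ for all $r\ge1$;*

*(iii) $|e_v|\le\theta:=1/\{12(d+2)^3\}$.*

*The laws of the $U_v$ and the tables of the functions $e_v$ have rational entries with $O(b)$ bits, and can be computed in time $nb^{O(1)}$.*

From now on these choices are fixed. For $W\subseteq V$ define the polynomial

$$
\Xi_W(z)=\mathrm E\prod_{v\in W}(1+ze_v)=\sum_{S\subseteq W}z^{|S|}\,\mathrm E\prod_{v\in S}e_v .
$$

The expectation in (4) is $\Xi_V(1)$. With $V_v=\{u\in V:u\le v\}$, write

$$
f_v(z)=\log\frac{\Xi_{V_v}(z)}{\Xi_{V_v\setminus\{v\}}(z)}=\sum_{j\ge1}f_{v,j}z^j .
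$$

**Proposition 4.** *(i) We have $|f_{v,j}|\le2^{-j}$ and $\log\Xi_V(1)=\sum_v\sum_{j\ge1}f_{v,j}$.*

*(ii) The coefficients $f_{v,1},\dots,f_{v,k}$ do not change if $V_v$ is replaced by $W_v=V_v\cap B_{2Kk}(v)$.*

### 2.4 Computation of the coefficients

It remains to find $k$ coefficients of $\Xi_W$ for sets $W$ with $O(k^D)$ vertices. Enumerating connected subsets costs $e^{O(k)}$, which would give only another polynomial-time algorithm.

We use instead the fact that each term of degree at most $k$ involves at most $k$ vertices. We construct a short list of cuts, each of which breaks $W$ into pieces with $O(k)$ vertices. Every set of at most $k$ vertices meets some cut on the list in only $O(k^{1-1/D}\log k)$ vertices. We enumerate that intersection and integrate over the pieces exactly. Formal variables ensure that each set is counted once.

**Proposition 5.** *Let $k\ge2$ and $|W|\le dk^D$. The coefficients of $z^0,\dots,z^k$ in $\Xi_W$ can be computed exactly in time*
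$$
b^{O(1)}\exp\{O(k^{1-1/D}\log^2k)\}.
$$
*They have a common denominator, and all numerators and denominators have $(bk)^{O(1)}$ bits.*

### 2.5 Algorithmic summary

Algorithm 1 collects the steps. The chain (2) is never simulated.

> **Algorithm 1: Deterministic approximation of $\log Z$**
>
> **Inputs:** a spin system satisfying Assumptions 1–3, and $\varepsilon\in(0,1]$.
>
> **Returns:** a number within $\varepsilon$ of $\log Z$.
>
> 1. Compute the factors of $G(\varnothing)$ in (6) and the tables of Proposition 3.
> 2. Set $k=\lceil\log_2(4n/\varepsilon)\rceil$.
> 3. For each $v$, compute $\Xi_{W_v}$ and $\Xi_{W_v\setminus\{v\}}$ up to degree $k$ by Proposition 5.
> 4. Take formal logarithms to obtain $f_{v,1},\dots,f_{v,k}$.
> 5. Return $\log G(\varnothing)+\sum_v\sum_{j\le k}f_{v,j}$, evaluated to within $\varepsilon/2$.

**Theorem 1.** *Under Assumptions 1–3, Algorithm 1 returns a number within $\varepsilon$ of $\log Z$ in time*
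$$
n\,b^{O(1)}\exp\{O(L^{1-1/D}\log^2L)\},\qquad L=3+\log(n/\varepsilon).
$$
*For weights of bounded bit length this is $n\,(n/\varepsilon)^{o(1)}$.*

## 3 Application to lattice models

### 3.1 Partition functions and marginals

Assumption 3 is known for the following models, so Theorem 1 applies to each of them when the weights are rational.

- The hard-core model, in which an independent set $I$ has weight $\lambda^{|I|}$, on any graph satisfying Assumption 1 with $\Delta\ge3$, for $\lambda<(\Delta-1)^{\Delta-1}/(\Delta-2)^\Delta$ (Weitz, 2006). On subsets of $\mathbb Z^2$ the range extends to $\lambda<2.538$ (Sinclair, Srivastava, Štefankovič and Yin, 2017).
- The ferromagnetic Ising model on subsets of $\mathbb Z^D$, at any inverse temperature $\beta<\beta_c(D)$ and with arbitrary bounded external fields of either sign. Here Assumption 3 follows from the inequality of Ding, Song and Sun (2023) and the exponential decay of Aizenman, Barsky and Fernández (1987).
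- The monomer–dimer model on subsets of $\mathbb Z^D$ at any fixed activity, viewed as a hard-core model on the line graph (Bayati, Gamarnik, Katz, Nair and Tetali, 2007).

Single marginals can be computed in a time that does not depend on $n$. The comparison here is with the $\varepsilon^{-2}$ cost of an ergodic average.

**Corollary 1.** *Under Assumptions 1–3, any conditional marginal $\mu_v^\tau(a)$ can be computed deterministically to within $\varepsilon$ in time $b^{O(1)}\exp\{O(L_0^{1-1/D}\log^2L_0)\}$, where $L_0=3+\log(1/\varepsilon)$.*

### 3.2 The free energy of the infinite lattice

For the hard-core model, let $\mathcal P(\lambda)$ be the limit of $|V|^{-1}\log Z$ along cubes $V\subset\mathbb Z^D$. For $D=2$, the number $\mathcal P(1)$ is the hard-square entropy. Combining Theorem 1 with the representation of Gamarnik and Katz (2009) gives the following.

**Corollary 2.** *Fix a rational $\lambda>0$ for which Assumption 3 holds, with the same constants, on all finite subsets of $\mathbb Z^D$. Then $\mathcal P(\lambda)$ can be computed to within $2^{-k}$ in time $\exp\{O(k^{1-1/D}\log^2k)\}$. In particular, the hard-square entropy can be computed to within $2^{-k}$ in time $\exp\{O(\sqrt k\log^2k)\}$.*

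The algorithms cited in the Introduction have bounds of the form $2^{O(k)}$ for the hard-square entropy.

### 3.3 Optimality of the exponent

The randomised exponential time hypothesis states that, for some $c>0$, no bounded-error algorithm decides 3-SAT on $N$ variables in time $O(2^{cN})$.

**Theorem 2.** *Fix an integer $D\ge2$, and let $q=4$ and $p=8D$. All spin systems on boxes of $\mathbb Z^D$ with weights in $\{p,p+1\}$ satisfy Assumptions 1–3 with constants depending only on $D$. Under the randomised exponential time hypothesis, no bounded-error algorithm approximates $\log Z$ to within $\varepsilon$ for all these systems in time*
$$
n^{O(1)}\exp\{o(\log^{1-1/D}(1/\varepsilon))\}.
$$

**Remark 1.** Under the same hypothesis, time $n^{O(1)}\varepsilon^{-o(1)}$ is impossible on general graphs of maximum degree three, even with strong spatial mixing. Thus the conclusion of Theorem 1 requires some restriction on the graph.

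## 4 Discussion

On graphs of polynomial growth, strong spatial mixing makes counting almost as cheap as reading the input. The approximate solution of the Poisson equation turns a strongly interacting system into a weakly perturbed product measure. The geometry of the graph then makes the expansion of that perturbation cheap to sum.

The result is asymptotic. The constants $K$ and $J$ are very large, and we make no claim about practical performance. The lower bound concerns inhomogeneous weights, so a particular constant such as the hard-square entropy may be easier to compute.

Several questions remain. A factor $\log^2L$ separates the exponents in Theorems 1 and 2. Proposition 3 uses polynomial growth to control the range of dependence, and we have not treated graphs of intermediate growth or planar graphs of exponential growth. Finally, Remark 1 concerns small $\varepsilon$. It leaves open whether almost linear time is possible on all bounded-degree graphs when $\varepsilon$ is fixed.

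# APPENDIX

## Proof of Proposition 1

The chain (2) ends only in configurations of positive weight. Let $x$ be such a configuration, and let $\tau_t$ be its restriction to $v_1,\dots,v_t$. The probability of the path $(\tau_t)$, multiplied by the value of $\prod_v(1+e_v)$ on that path, is

$$
\prod_{t=1}^n\frac{G(\tau_t)}{P_{v_t}G(\tau_{t-1})}\cdot\frac{P_{v_t}G(\tau_{t-1})}{G(\tau_{t-1})}=\frac{w(x)}{G(\varnothing)}.
$$

Summing over $x$ gives (4). ∎

## Proof of Proposition 2

*A lower bound on marginals.* Suppose that $\tau+(v,a)$ is admissible. Condition $\mu^\tau$ further on all spins at distance at least two from $v$. Adding $(v,a)$ to the resulting pinning preserves admissibility, because no further neighbour of $v$ has been pinned. By Assumption 2 the spin $a$ still has positive probability.

At most $\Delta+1$ spins remain free, and their conditional weights are products of at most $(\Delta+1)^2$ factors. Averaging over the extra conditioning gives

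$$
\mu_v^\tau(a)\ge c_0:=q^{-(\Delta+1)}C_0^{-2(\Delta+1)^2}.
$$

If $\tau+(v,a)$ is not admissible, then $\mu_v^\tau(a)=0$. In particular, the support of $\mu_v^\tau$ depends on $\tau$ only inside $B_1(v)$.

*Pinnings of different sets.* Let $\tau$ and $\eta$ be admissible pinnings that leave $v$ unpinned and coincide inside $B_r(v)$, with $r\ge1$. They need not pin the same set outside this ball. Both $\mu_v^\tau$ and $\mu_v^\eta$ are mixtures of marginals under admissible pinnings that fix all of $V\setminus B_r(v)$ and coincide inside $B_r(v)$. Assumption 3 applies to every pair of these. Together with the lower bound, this gives

$$
|\log\mu_v^\tau(a)-\log\mu_v^\eta(a)|\le C_3e^{-\gamma r},\qquad C_3=C_1/c_0, \tag{8}
$$

for each $a$ in the common support. In particular, $p_v^\tau$ and $\mu_v^\tau$ have the same support, so $G$ is well defined. On that support their logarithms differ by at most $C_3e^{-\gamma\ell}$.

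*Locality.* Let $x=x(\tau)$ and $x'=x(\tau')$. These configurations agree outside $B_{\Delta+1}(u)$. Call $v$ *near* if it lies in $B_{\ell+\Delta+1}(u)$, and *far* otherwise.

If an unpinned $v$ is far, at distance $j$ from $u$, then $x_v=x'_v$. Moreover $\tau[v]$ and $\tau'[v]$ coincide inside $B_{j-\Delta-2}(v)$, which contains $B_\ell(v)$. The factors of $G(\tau)$ and $G(\tau')$ belonging to $v$ therefore cancel.

The factor belonging to a near vertex $v$ depends on $\tau$ only inside $B_{\ell+\Delta+1}(v)\subseteq B_\rho(u)$. The ratio $w(x')/w(x)$ depends on $\tau$ only inside $B_{2\Delta+3}(u)\subseteq B_\rho(u)$. This proves the first claim. It also expresses $G(\tau')/G(\tau)$ through a number of local factors that depends only on $\ell$ and the constants.

*Accuracy.* By (6),

$$
\log\frac{G(\tau)}{Z(\tau)}=\sum_{v\text{ unpinned}}\left\{\log\mu_v^{\tau[v]}(x_v)-\log p_v^{\tau[v]}(x_v)\right\}.
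$$

Subtract this from the same identity for $\tau'$. Since $Z(\tau')/Z(\tau)=\mu_u^\tau(a)$, the difference is the quantity to be bounded in (7).

A near vertex contributes at most $2C_3e^{-\gamma\ell}$. For a far vertex at distance $j$, the surrogate terms cancel, and (8) bounds what remains by $C_3e^{-\gamma(j-\Delta-2)}$. By Assumption 1 the total is at most

$$
2C_0C_3(\ell+\Delta+1)^De^{-\gamma\ell}+C_0C_3\sum_{j>\ell+\Delta+1}j^De^{-\gamma(j-\Delta-2)}\le C_2\ell^De^{-\gamma\ell}.\qquad\blacksquare
$$

## Proof of Proposition 3

Colour $V$ greedily so that distinct vertices within distance $\rho$ receive different colours. This uses $\chi\le C_0\rho^D$ colours. Enumerate $V$ by increasing colour.

When a vertex $v$ of colour $j$ is reached, the pinned vertices in $B_\rho(v)$ are exactly those of smaller colour. By Proposition 2, both $e_v$ and the transition probabilities (2) are functions of the spins at these vertices.

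Generate the spin at $v$ by inverting its distribution function at an independent uniform point of $[0,1]$. As the local pinning ranges over all admissible possibilities, the values of these distribution functions divide $[0,1]$ into at most $J=q^{1+|B_\rho(v)|}$ intervals, and we take the largest such $J$ over $v$. Let $U_v$ record the interval that contains the uniform point. The spin at $v$ is determined by $U_v$ and the local pinning.

By induction on $j$, the spin and the residual at a vertex $v$ of colour $j$ are functions of $(U_u:u\in B_{j\rho}(v))$. Thus (i) holds with $K=\lceil C_0\rho^{D+1}\rceil$, and (ii) holds with $d=\lceil C_0(2K)^D\rceil$.

Sum (7), in exponentiated form, over the admissible spins $a$. Since $\sum_a\mu_v^\tau(a)=1$, we obtain

$$
|\log(1+e_v)|\le C_2\ell^De^{-\gamma\ell}.
$$

The number $d$ grows only polynomially in $\ell$, so (iii) holds for a sufficiently large constant $\ell$.

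With this choice, each table has bounded size. Each entry is obtained from the input weights by a bounded number of arithmetic operations and comparisons. ∎

## Proof of Proposition 4

Families of residuals indexed by disjoint sets with no $H$-edge between them depend on disjoint sets of variables $U_u$. They are therefore independent.

(i) Put $\alpha=1/(d+2)$. We show by induction on $|W|$ that, for $|z|\le2$ and $v\in W$,

$$
\Xi_W(z)\ne0,\qquad\left|\frac{\Xi_W(z)}{\Xi_{W\setminus\{v\}}(z)}-1\right|\le\alpha . \tag{9}
$$

The induction starts from $\Xi_\varnothing=1$. Group the sets $S\ni v$ according to the component $C$ of $v$ in $H[S]$. Writing $N[C]$ for $C$ together with its $H$-neighbours, independence gives

$$
\Xi_W-\Xi_{W\setminus\{v\}}=\sum_{\substack{v\in C\subseteq W\\ C\text{ connected}}}z^{|C|}\Big(\mathrm E\prod_{u\in C}e_u\Big)\,\Xi_{W\setminus N[C]}.
$$

The set $W\setminus N[C]$ is obtained from $W\setminus\{v\}$ by deleting at most $(d+1)|C|$ vertices. By the induction hypothesis,

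$$
\left|\frac{\Xi_{W\setminus N[C]}}{\Xi_{W\setminus\{v\}}}\right|\le(1-\alpha)^{-(d+1)|C|}\le e^{|C|}.
$$

A connected set of size $j$ containing $v$ is the range of a walk of length $2(j-1)$ from $v$. There are thus at most $d^{2j}$ such sets. Since $2ed^2\theta\le\alpha/2$, the modulus in (9) is at most

$$
\sum_{j\ge1}(2ed^2\theta)^j\le\sum_{j\ge1}(\alpha/2)^j\le\alpha .
$$

As $\alpha<1$, this also shows that $\Xi_W(z)\neq0$, which completes the induction.

Since $\alpha\le1/3$, the principal branch of $f_v$ is analytic on a neighbourhood of $\{|z|\le2\}$, and $|f_v|\le\log(3/2)<1$ on that disc. Cauchy's estimate gives $|f_{v,j}|\le2^{-j}$. At $z=1$ all the ratios are positive, and their product is $\Xi_V(1)$. This proves (i).

(ii) Define the formal power series

$$
\psi(C)=\sum_{T\subseteq C}(-1)^{|C\setminus T|}\log\Xi_T .
$$

Möbius inversion gives $\log\Xi_W=\sum_{C\subseteq W}\psi(C)$. Hence

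$$
f_v=\sum_{v\in C\subseteq V_v}\psi(C).
$$

If $C$ splits into two nonempty parts with no $H$-edge between them, then $\log\Xi_T$ is additive over the parts, and $\psi(C)=0$.

Next, give each vertex $u$ its own variable $z_u$. The multivariate version of $\psi(C)$ vanishes when $z_u=0$ for any $u\in C$, because the terms for $T$ and $T\cup\{u\}$ cancel. It is therefore divisible by $\prod_{u\in C}z_u$, and so $\psi(C)=O(z^{|C|})$.

Up to degree $k$, only connected sets $C\ni v$ with $|C|\le k$ contribute to $f_v$. All of them lie in $B_{2Kk}(v)$. ∎

## Proof of Proposition 5

Let $N=\lceil dk^D\rceil$ and $h=\lceil\log(N+2)\rceil=O(\log k)$. Let $\kappa$ be a constant bounding $|B_K(v)|$. The first three steps use ball growing (Awerbuch, 1985), nested dissection (Lipton, Rose and Tarjan, 1979) and multiplicative weights (Arora, Hazan and Kale, 2012). We prove the versions that we need.

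**Step 1: one cut.** *Given $Y\subseteq W$, positive weights $\omega$ on $Y$ and an integer $s\ge1$, one can find in polynomial time a set $A\subseteq Y$ with $\omega(A)\le\omega(Y)/s$ such that every component of $H[Y\setminus A]$ has at most $d(2sh)^D$ vertices.*

Start with $Y'=Y$ and $A=\varnothing$. Choose a vertex $u$ of largest weight in $Y'$, and let $R_r$ be the ball of radius $r$ about $u$ in $H[Y']$. Take the least $r\ge0$ such that

$$
\omega(R_{r+1}\setminus R_r)\le\omega(R_r)/s .
$$

Then $(1+1/s)^r\omega(u)\le\omega(R_r)\le N\omega(u)$, so $r\le2sh$. Add $R_{r+1}\setminus R_r$ to $A$, remove $R_{r+1}$ from $Y'$, and repeat until $Y'$ is empty.

The retained balls are disjoint and no $H$-edge joins two of them. Each has at most $d(2sh)^D$ vertices by Proposition 3(ii). Summing the stopping inequalities gives the bound on $\omega(A)$.

**Step 2: integration over a piece.** *Let $Y\subseteq W$ have at most $y$ vertices. For $v\in Y$, let $g_v$ be a tabulated function of $(U_u:u\in B_K(v))$ with values in a commutative algebra over $\mathbb Q$. Fix the values of any subset of the variables. The expectation of $\prod_{v\in Y}g_v$ over the other variables can be computed with $\exp\{O(hy^{1-1/D})\}$ operations.*

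Put $s=\lfloor(y/2d)^{1/D}/(2h)\rfloor$. If $s\ge1$, apply Step 1 with unit weights. If $s=0$, take $A=Y$. In both cases $|A|=O(hy^{1-1/D})$, and every component of $H[Y\setminus A]$ has at most $y/2$ vertices.

Enumerate the values of the variables in $\bigcup_{v\in A}B_K(v)$ that are not yet fixed. There are at most $J^{\kappa|A|}$ possibilities. For each of them the factors indexed by $A$ are constant. The remaining expectation is a product over components, and each factor is evaluated recursively. The number of operations $\mathcal T(y)$ satisfies

$$
\mathcal T(y)\le\exp\{O(hy^{1-1/D})\}\,\big(y\,\mathcal T(y/2)+N^{O(1)}\big).
$$

Since $\log N\le h$ and $1-1/D\ge1/2$, summing a geometric series gives $\log\mathcal T(y)=O(hy^{1-1/D})$.

**Step 3: a list of cuts.** Now set

$$
s=\lceil k^{1/D}/h\rceil,\qquad M=sh,\qquad t=\lfloor3k/s\rfloor .
$$

Then $M=O(k^{1/D})$ and $t\le3hk^{1-1/D}$. Construct $A_1,\dots,A_M$ successively by applying Step 1 to $W$ with this $s$. In round $i$ use the weights

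$$
\omega_i(v)=2^{\#\{j<i\,:\,v\in A_j\}}.
$$

Every component of $H[W\setminus A_i]$ has at most $d(2M)^D=O(k)$ vertices.

Each round multiplies the total weight by at most $1+1/s$. The final total weight is therefore at most $Ne^{M/s}\le e^{2h}$. It follows that each vertex belongs to at most $2h/\log2\le3h$ of the cuts. If $S\subseteq W$ and $|S|\le k$, then $\sum_i|S\cap A_i|\le3hk$. Hence

$$
|S\cap A_i|\le t\quad\text{for at least one }i\le M. \tag{10}
$$

**Step 4: counting each set once.** Work in $\mathbb Q[z,y_1,\dots,y_M]$ modulo $z^{k+1}$, and put $\zeta_v=z\prod_{j:\,v\in A_j}y_j$. In every polynomial below, the degree of a monomial in each $y_j$ is at most its degree in $z$. Such a polynomial has at most $(k+1)^{M+1}$ coefficients.

For $i\le M$ define

$$
F_i=\sum_{\substack{T\subseteq A_i\\|T|\le t}}\mathrm E\Big[\prod_{v\in T}\zeta_ve_v\prod_{v\in W\setminus A_i}(1+\zeta_ve_v)\Big]. \tag{11}
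$$

Expanding the last product gives

$$
F_i=\sum_{\substack{S\subseteq W,\ |S|\le k\\|S\cap A_i|\le t}}z^{|S|}\prod_{j=1}^My_j^{|S\cap A_j|}\;\mathrm E\prod_{v\in S}e_v .
$$

Keep only the monomials of $F_i$ whose degree in $y_j$ exceeds $t$ for every $j<i$, and then set all $y_j=1$. What remains is the contribution of the sets $S$ for which $i$ is the first index satisfying (10). Summing over $i$ gives $\Xi_W$ up to degree $k$.

**Step 5: cost.** To evaluate (11), enumerate $T$ and the values of the variables in $\bigcup_{v\in T}B_K(v)$. The number of possibilities is at most

$$
(N+1)^tJ^{\kappa t}=\exp\{O(h^2k^{1-1/D})\}.
$$

For each possibility, the product over $T$ is constant and the remaining expectation factorises over the components of $H[W\setminus A_i]$. By Step 2, each component costs $\exp\{O(hk^{1-1/D})\}$ operations on polynomials. One such operation costs $(k+1)^{O(M)}=\exp\{O(hk^{1/D})\}$ rational operations. Since $1/D\le1-1/D$, the total number of rational operations is $\exp\{O(k^{1-1/D}\log^2k)\}$.

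Finally, the computation uses $O(N)$ table entries, each with $O(b)$ bits. Every intermediate coefficient is a sum of at most $e^{O(N)}$ products of distinct entries. The product of all their denominators is therefore a common denominator, and every numerator and denominator has $O(Nb)$ bits. ∎

## Proof of Theorem 1

By Propositions 1 and 4(i),

$$
\log Z=\log G(\varnothing)+\sum_v\sum_{j\ge1}f_{v,j}.
$$

The terms with $j>k$ contribute at most $n2^{-k}\le\varepsilon/4$. By Proposition 4(ii), the algorithm computes the other terms exactly. The total error is thus at most $\varepsilon$.

We have $|W_v|\le dk^D$ and $k=O(L)$, so the $2n$ uses of Proposition 5 fit within the stated time. Each formal logarithm takes $(bk)^{O(1)}$ bit operations.

By (6), $\log G(\varnothing)$ is a signed sum of $O(n)$ logarithms of rationals with $O(b)$ bits. Round each of these logarithms, and each of the $n$ sums $\sum_{j\le k}f_{v,j}$, to a sufficiently small multiple of $\varepsilon/n$ in accuracy before adding. This costs $n(bL)^{O(1)}$. ∎

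## Proof of Corollary 1

If $\tau+(v,a)$ is not admissible, return zero. Otherwise form $\tau^\circ$ as in (5), with a radius $r=O(L_0)$ in place of $\ell$. By (8), we can choose $r$ so that $|\mu_v^\tau(a)-\mu_v^{\tau^\circ}(a)|\le\varepsilon/2$.

Absorb each edge weight between a pinned and an unpinned vertex into the weight of the unpinned one. This gives a spin system on the unpinned vertices of $B_r(v)$. Its admissible pinnings correspond to the admissible extensions of $\tau^\circ$ in this ball. Its conditional marginals are conditional marginals of $\mu$. It therefore satisfies Assumptions 1–3, with $C_0$ replaced by $C_0^{\Delta+1}$ and $b$ by $O(b)$. The same is true after $v$ is pinned to $a$.

The probability $\mu_v^{\tau^\circ}(a)$ is a known vertex weight times the ratio of these two partition functions. Both systems have $O(L_0^D)$ vertices. Apply Theorem 1 to each with accuracy $\varepsilon/16$. ∎

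## Proof of Corollary 2

Write $Z_Y$ for the hard-core partition function on $Y$, and order $\mathbb Z^D$ lexicographically. For a cube $V$,

$$
\log Z_V=-\sum_{v\in V}\log\mu(v\text{ is empty}\mid\text{all }u<v\text{ are empty}).
$$

Every term lies between $0$ and $\log(1+\lambda)$ once the sign is included. Let $Y_r=\{u\in\mathbb Z^D:u\ge0,\ \|u\|_1\le r\}$.

Suppose that the lattice ball of radius $r$ about $v$ lies in $V$. By (8), pinning every vertex outside that ball to be empty changes the term for $v$ by $O(e^{-\gamma r})$. After this change the term equals $\log Z_{Y_r}-\log Z_{Y_r\setminus\{0\}}$. The proportion of other vertices tends to zero as the cube grows. Hence

$$
\mathcal P(\lambda)=\log Z_{Y_r}-\log Z_{Y_r\setminus\{0\}}+O(e^{-\gamma r}).
$$

Take $r=O(k)$ and apply Theorem 1 twice with accuracy $2^{-k-2}$. For hard squares, Assumption 3 holds by Weitz (2006), because $\Delta=4$ and $1<27/16$. ∎

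## Proof of Theorem 2

*The assumptions.* Assumptions 1 and 2 are immediate. Changing one neighbouring spin changes a single-site conditional law by at most $1-(1+1/p)^{-2}\le2/p$ in total variation. These influences sum to at most $4D/p=1/2$ at each site. Dobrushin's comparison theorem (Georgii, 2011, Theorem 8.20) then gives Assumption 3 with the bound $2^{1-r}$.

*The hard problem.* We use two known results.

- If satisfiability of 3-CNF formulas with at most one solution can be decided in randomised time $O(2^{\delta N})$ for every $\delta>0$, then the same holds for general 3-SAT (Calabro, Impagliazzo, Kabanets and Paturi, 2008).
- For every $\delta>0$, a 3-CNF formula on $N$ variables can be rewritten, in time $2^{\delta N}N^{O(1)}$, as a disjunction of at most $2^{\delta N}$ 3-CNF formulas with $O_\delta(N)$ clauses each (Impagliazzo, Paturi and Zane, 2001).

If the original formula has at most one solution, so does each formula in the disjunction. It therefore suffices to decide, in time $2^{o(m)}$, formulas that have $m$ literal occurrences and at most one solution. Errors over the disjunction are controlled by repetition.

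*Embedding in a box.* The layout is in the spirit of the cube wiring of de Berg, Bodlaender, Kisfaludi-Bak, Marx and van der Zanden (2020). Let $s=\lceil m^{1/(D-1)}\rceil$ and fix a Hamiltonian path of the grid $[s]^{D-1}$. Consider two placements of the literal occurrences along this path. In the first they are grouped by variable, and in the second by clause.

Every permutation of this grid is a product of $T=(2D-3)s$ rounds, each of which swaps the endpoints of a possibly empty matching. The rounds can be found in polynomial time. This follows from the routing bounds $\mathrm{rt}(\text{path on }s\text{ vertices})\le s$ and $\mathrm{rt}(G_1\times G_2)\le2\,\mathrm{rt}(G_1)+\mathrm{rt}(G_2)$ of Alon, Chung and Graham (1994). Choose rounds that take the first placement to the second.

Let $V=[s]^{D-1}\times\{0,\dots,T+1\}$, so that $n=O(m^{D/(D-1)})$. A spin is a pair of bits, called input and output. Impose the following constraints, each of which involves one vertex or one edge.

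1. In layer $0$, output equals input. Consecutive occurrences of the same variable carry the same bit, and unused positions carry zero.
2. The input of each vertex above layer $0$ equals the output of the vertex below it.
3. In layer $i$, for $1\le i\le T$, two vertices matched in round $i$ each output the other's input. An unmatched vertex outputs its own input.
4. In the last layer, the first occurrence in a clause outputs the value of its literal. Each later occurrence outputs the disjunction of its literal and the preceding output. The last output of each clause equals one, and unused positions output zero.

An assignment of the variables determines all the spins through these rules. The condition on the last output of each clause holds exactly when the assignment satisfies the formula. Thus the configurations obeying all constraints correspond bijectively to the satisfying assignments.

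*The weights.* Give a vertex or edge the weight $p+1$ if all its constraints hold, and $p$ otherwise. Modulo $p$, the weight $w(x)$ is one if $x$ obeys all constraints and zero otherwise. Hence $Z\bmod p$ is the number of satisfying assignments, which is zero or one.

The integer $Z$ is at most $\{4(p+1)^{D+1}\}^n$. An approximation of $\log Z$ to within

$$
\varepsilon=\tfrac18\{4(p+1)^{D+1}\}^{-n}
$$

therefore determines $Z$ by exponentiation and rounding. For this $\varepsilon$ we have $\log^{1-1/D}(1/\varepsilon)=O(n^{1-1/D})=O(m)$. An algorithm with the running time in the theorem would decide the formula in time $2^{o(m)}$, contrary to the hypothesis. ∎

## Proof of Remark 1

In the preceding construction keep only the first and last layers, each as a path on $m$ vertices. Join the two copies of each literal occurrence by an edge carrying constraint 2, and take $p=16$.

The graph has maximum degree three and $2m$ vertices. The influences at each site sum to at most $6/p<1/2$, so strong spatial mixing holds. An accuracy $\varepsilon=e^{-\Theta(m)}$ again determines $Z$. Time $n^{O(1)}\varepsilon^{-o(1)}$ would therefore decide the formula in time $2^{o(m)}$. ∎
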